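\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\allowdisplaybreaks

\begin{document}
\title[Implosion without vacuum for 2D MHD]{Finite time implosion without vacuum for the two dimensional viscous MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang, Xin and Yan proved that strong solutions of the two dimensional viscous, non-resistive, compressible MHD equations break down when a vacuum disc carries magnetic flux. We show that singularities also form without vacuum. The magnetic field is perpendicular to the plane of the flow, the viscosities are arbitrary constants, and the pressure is $A\rho^\gamma$ with $\gamma=1$ or $\gamma>1$ close to $1$. We construct smooth data, constant outside a compact set, for which the density stays bounded below while the density and the magnetic field become infinite at one point in finite time. For $\gamma=1$ they grow like $(T-t)^{-4/3}$ and $(T-t)^{-2/3}$. The solutions approach a new smooth self-similar implosion of ideal MHD, which is fast enough to overcome viscosity in two dimensions. The proof uses no computer assistance.
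\end{abstract}
\maketitle

\section{Introduction}

We study a viscous, perfectly conducting gas that moves in the plane and carries a vertical magnetic field $(0,0,B)$. The compressible MHD equations then take the form
\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla\big(p+\tfrac12B^2\big)=\mu\Delta u+(\mu+\lambda)\nabla\dv u,\\
&B_t+\dv(Bu)=0,
\end{aligned}\right.
\end{equation}
for $x\in\R^2$. Here $\rho$ is the density and $u\in\R^2$ is the velocity. The constant viscosities and the pressure satisfy
\begin{equation}\label{phys}
\mu>0,\quad \mu+\lambda\ge0,\qquad p=A\rho^\gamma,\quad A>0,\ \gamma\ge1 .
\end{equation}
We prescribe initial data $(\rho_0,u_0,B_0)$ and a far field state $(\rho_\infty,0,B_\infty)$ with $\rho_\infty>0$. A solution is called \emph{radial} if $\rho$ and $B$ depend only on $(|x|,t)$ and $u$ is $x$ times such a function.

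Local solvability for systems of this type goes back to Vol'pert--Hudjaev \cite{VH} and Kawashima \cite{Ka}. For \eqref{mhd}, Li--Sun \cite{LS} constructed global weak solutions with large data. Dong--Wu--Zhai \cite{DWZ} obtained global strong solutions near equilibrium, and Li--L\"u--Yuan \cite{LLY} obtained them for small energy. These works leave open whether large smooth solutions stay smooth.

The known breakdown results for viscous gases fall into two groups. Those in the first group rely on vacuum. They include the theorems of Xin \cite{X} and Xin--Yan \cite{XY}, and the theorem of Huang--Xin--Yan \cite{HXY} on two dimensional non-resistive MHD with an azimuthal field, which is our starting point. In \cite{HXY} the gas has no inertia in a vacuum disc, and the balance of viscous and Lorentz forces there limits the life span. The argument does not apply to positive densities, and it does not describe the singularity.

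The second group consists of implosions. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} found smooth self-similar solutions of the isentropic Euler equations and used them to prove blowup for the Navier--Stokes equations. Further profiles, positive far fields and non-radial data were treated in \cite{BCG,CGSS,SWWZ}, and Gu--Huang \cite{GH} recently included heat conduction. All these viscous theorems are three dimensional. Inviscid implosions exist in the plane \cite{MRRS,LZ}, but the isentropic ones are too slow to overcome viscosity; see Remark \ref{nofield}.

In this paper we prove that smooth solutions of \eqref{mhd} can implode with density bounded below, provided $\gamma\ge1$ is close to $1$ (Theorem \ref{blowup}). To our knowledge, this is the first singularity without vacuum for a two dimensional barotropic viscous flow, with or without a magnetic field.

The ideas are as follows. Put $\tau=T-t$ and consider a collapse with length scale $\tau^\alpha$ and density $\tau^{-\sigma}$. The collapsing region has mass $\tau^\eta$, where $\eta=2\alpha-\sigma$, and the ratio of viscous to inertial forces is $\tau^{1-\eta}$. So we need an inviscid profile with
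\[
\eta<1 .
\]
A smooth profile must cross a sonic circle, where a compatibility condition holds. For a gas without magnetic field this condition forces $\eta\ge1$.

The first key element is that $b=B/\rho$ is transported by the flow. If $b$ vanishes quadratically at the center, the inner gas is less magnetized than the outer gas at every scale. The resulting inward force enters the sonic condition with the favorable sign. Moreover, exact self-similarity now fixes the exponents, and gives $\eta=2/3$ when $\gamma=1$.

The second key element is the construction of the profile. It solves a three dimensional dynamical system with a curve of sonic points. We shoot from this curve and show that the two ends of an explicit arc lead to different behavior near the center. One end of the arc is a resonance. The use of resonances to select smooth profiles comes from \cite{MRRS,BCG}. A transported quantity vanishing at the center also appears in the non-isentropic Euler implosions of Chen--Shkoller--Vicol \cite{CSV}. There the whole pressure vanishes at the center, whereas here it is positive. Converging shocks in cylindrical MHD have been studied in the physics literature, for instance in \cite{PMWS}.

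Finally we pass from the profile to a viscous solution. We follow the general scheme of \cite{MRRS,BCG}: high order damping, a finite dimensional unstable space, and a topological choice of data. The damping comes from the monotonicity of the Mach number, which our shooting argument provides.

\section{Local existence}

In the variables $(\rho,B,u)$, system \eqref{mhd} becomes symmetric hyperbolic--parabolic after multiplication by $\operatorname{diag}(p'(\rho)/\rho,1,\rho,\rho)$. We use the following classical result \cite{VH,Ka}. Let $\mathcal S$ be the Schwartz class.

\begin{theorem}[Local smooth solutions]\label{local}
Let $\rho_0>0$ and $(\rho_0-\rho_\infty,u_0,B_0-B_\infty)\in\mathcal S$. Then \eqref{mhd} has a unique maximal solution with $\rho>0$ and
\[
(\rho-\rho_\infty,u,B-B_\infty)\in C^1([0,T^*);\mathcal S).
\]
It depends continuously on the data, and it is radial if the data are. If $T^*<\infty$, then $\|\rho^{-1}\|_{L^\infty}+\|(\rho,u,B)\|_{W^{2,\infty}}$ is unbounded on $[0,T^*)$.
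\end{theorem}

\begin{remark}
The references work in Sobolev spaces. Polynomial weights are propagated by repeating the same energy estimates with bounded approximations of the weights. For radial fields $\nabla\dv u=\Delta u$, so the viscous term equals $\nu\Delta u$ with $\nu=2\mu+\lambda>0$.
\end{remark}

\section{Finite time blow-up}

Define
\begin{equation}\label{exp}
\alpha=\frac{4-\gamma}{\gamma+2},\quad \sigma=\frac4{\gamma+2},\quad \eta=\frac{4-2\gamma}{\gamma+2},\quad \delta=1-\eta .
\end{equation}
These numbers satisfy
\[
\eta=2\alpha-\sigma,\quad (\gamma-1)\sigma=2(1-\alpha),\quad \gamma\sigma=2(\sigma-\eta),\quad 2\alpha-1=\tfrac32\eta .
\]
For $\gamma=1$ they are $\alpha=1$, $\sigma=\frac43$, $\eta=\frac23$, $\delta=\frac13$. Our main result is the following.

\begin{theorem}[Blowup without vacuum]\label{blowup}
There is $\gamma_*>1$ with the following property. Assume \eqref{phys} with $1\le\gamma<\gamma_*$, and let $\rho_\infty>0$, $B_\infty\in\R$. For every sufficiently small $T>0$ there are radial data with
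\[
\rho_0>0,\qquad(\rho_0-\rho_\infty,u_0,B_0-B_\infty)\in C_c^\infty(\R^2),
\]
whose smooth solution has life span exactly $T$. With $\tau=T-t$,
\begin{equation}\label{rhobd}
\rho(x,t)\asymp 1+(\tau^\alpha+|x|)^{-\sigma/\alpha}\qquad\text{on }\R^2\times[0,T),
\end{equation}
and $u$, $B$ stay bounded outside every neighborhood of the origin. As $t\uparrow T$,
\begin{equation}\label{conv}
\big(\tau^\sigma\rho,\ \tau^{1-\alpha}u,\ \tau^{\gamma\sigma/2}B\big)(\tau^\alpha y,t)\longrightarrow(\bar\rho,\bar U,\bar b\bar\rho)(y)\quad\text{in }C^2_{\rm loc}(\R^2),
\end{equation}
where $(\bar\rho,\bar U,\bar b)$ is the profile of Theorem \ref{profile}. Moreover,
\[
\rho(0,t)=(\bar\rho(0)+o(1))\,\tau^{-\sigma},\qquad \|B(t)\|_{L^\infty}\asymp\tau^{-\gamma\sigma/2},\qquad \|u(t)\|_{L^\infty}\asymp\tau^{\alpha-1}.
\]
\end{theorem}

\begin{remark}
By \eqref{rhobd}, no vacuum appears even at time $T$. For $\gamma=1$ the velocity stays bounded, and for $\gamma>1$ it blows up. The proof also works when $\mu=\lambda=0$.
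\end{remark}

\begin{remark}
The setting differs from that of \cite{HXY}, where the field lies in the plane, the domain is a disc and $\gamma>1$ is arbitrary. We do not compute $\gamma_*$. Our data are selected by adjusting finitely many parameters, and we do not claim that the blowup is stable. The case $B\equiv0$ is not settled here.
\end{remark}

The functions
\begin{equation}\label{ss}
\rho=\tau^{-\sigma}\bar\rho(y),\quad u=\tau^{\alpha-1}\bar U(y),\quad B/\rho=\tau^\eta\,\bar b(y),\qquad y=x/\tau^\alpha,
\end{equation}
solve \eqref{mhd} with $\mu=\lambda=0$ if, with $v=\alpha y+\bar U$,
\begin{equation}\label{prof}
\begin{gathered}
\dv(\bar\rho v)=\eta\bar\rho,\qquad v\cdot\nabla\bar b=\eta\bar b,\\
(1-\alpha)\bar U+v\cdot\nabla\bar U+\bar\rho^{-1}\nabla\big(p(\bar\rho)+\tfrac12\bar b^2\bar\rho^2\big)=0 .
\end{gathered}
\end{equation}
Write $r=|y|$. Let $\bar c=(p'(\bar\rho)+\bar b^2\bar\rho)^{1/2}$ be the magnetosonic speed and $M=|v|/\bar c$ the Mach number.

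\begin{theorem}[Smooth magnetized profile]\label{profile}
There is $\gamma_*\in(1,\frac32)$ such that for $1\le\gamma<\gamma_*$ system \eqref{prof} has a radial solution in $C^\infty(\R^2)$ with these properties.
\begin{enumerate}
\item $\bar\rho>0$ everywhere, $\bar b>0$ and $v\cdot y>0$ for $y\ne0$, and $\nabla v(0)=\frac\eta2I$.
\item There is $r_s>0$ such that $\p_rM>0$ on $[0,r_s]$, $M(r_s)=1$, and $M>1$ for $r>r_s$.
\item As $r\to\infty$, the functions
\[
\frac{\bar U\cdot y}{r^2},\quad r\p_r\log\bar\rho+\frac\sigma\alpha,\quad r\p_r\log\bar b-\frac\eta\alpha,\quad r\p_r\log\bar c-1+\frac1\alpha
\]
and all their $r\p_r$ derivatives are $O(r^{-1/\alpha})$.
\end{enumerate}
\end{theorem}

We prove Theorem \ref{profile} now. Theorem \ref{blowup} is deduced from it in Sections 4 and 5.

\begin{proof}[Proof of Theorem \ref{profile}] There are six steps.

\medskip
\noindent{\it Step 1. Reduction to a dynamical system.}
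Write $v=\frac13X(r)y$. Let a prime denote $d/d\xi=Xr\,d/dr$, and set
\begin{equation}\label{GH}
Y=-\frac{\bar\rho\,'}{\bar\rho},\qquad G=\frac{A\gamma\bar\rho^{\gamma-1}}{|v|^2},\qquad H=\frac{\bar b^2\bar\rho}{|v|^2},\qquad D=G+H-1 .
\end{equation}
Thus $M=(1+D)^{-1/2}$. Equations \eqref{prof} give $\bar b'=3\eta\bar b$ and
\begin{equation}\label{ode}
\begin{gathered}
X'=X(Y-2X+3\eta),\qquad G'=G\big(2X-(\gamma+1)Y-6\eta\big),\\
H'=H(2X-3Y),\qquad DY=N:=3\eta H-\frac{3\eta}2-X-\frac{9\alpha(1-\alpha)}X .
\end{gathered}
\end{equation}
Conversely, take a solution of \eqref{ode} with $X,G,H>0$. Define $r,\bar\rho,\bar b$ by $r'=Xr$, $\bar\rho\,'=-Y\bar\rho$ and $\bar b'=3\eta\bar b$. Choose the constants of integration so that \eqref{GH} holds at one point. Then \eqref{GH} holds everywhere, and we obtain a solution of \eqref{prof}.

The relations $DY=N$ and $G=1+D-H$ express $G,H$ through $(X,D,Y)$. So \eqref{ode} is equivalent to a system that gives $X'$, $D'$ and $DY'$ as analytic functions of $(X,D,Y,\gamma)$.

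\emph{In Steps 2--4 we take $\gamma=1$.} Then $N=2H-1-X$, and this system is
\begin{equation}\label{XDY}
X'=X(2+Y-2X),\qquad D'=-L-DK,\qquad DY'=Q+Dg(Y),
\end{equation}
where $\omega=(5+X)/2$ and
\begin{gather*}
L=2-4X+\omega Y,\qquad K=4-2X+\tfrac12Y^2,\\
Q=4X^2-(1+8X)Y+\omega Y^2,\qquad g(Y)=\tfrac12Y(2-Y)(4-Y).
\end{gather*}

\medskip
\noindent{\it Step 2. Crossing the sonic surface $D=0$.}
For $0\le X\le1$ put
\[
q=\sqrt{1+16X+24X^2-8X^3},\qquad d=\frac{5-q}2,\qquad Y_0=\frac{1+8X-q}{2\omega},
\]
and $Z=Y-Y_0(X)$. The function $q$ is increasing, $Y_0$ is the smaller root of $Q$, and
\[
Q=Z(\omega Z-q),\qquad L=d+\omega Z .
\]
Consequently
\begin{equation}\label{Z}
Z'=\frac{Z(\omega Z-q)}D+f,\qquad f(X,Y)=g(Y)-\frac{dY_0}{dX}X(2+Y-2X).
\end{equation}
Let $f_0(X)=f(X,Y_0(X))$. We claim that
\begin{equation}\label{f0}
0<Y_0(X)<\tfrac35X\quad\text{and}\quad f_0(X)>0\qquad\text{for }0<X\le1 .
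\end{equation}
The first assertion follows from $Q(X,0)>0$ and $Q(X,\frac35X)=X(-\frac35+\frac1{10}X+\frac9{50}X^2)<0$. For the second, let $Y=Y_0(X)$. Then $q=1+8X-(5+X)Y$, and $Q=0$ gives
\[
qX\frac{dY_0}{dX}=X\big(8X-8Y+\tfrac12Y^2\big)=Y\big(2+8X-5Y-\tfrac12XY\big).
\]
Insert this in $qf_0$, expand, and replace $16X^2$ by $4(1+8X)Y-4\omega Y^2$. The result is
\[
\frac{qf_0}Y=20X-(11+13X+X^2)Y+\tfrac12Y^2\big(21+11X-(5+X)Y\big)>5X ,
\]
which proves \eqref{f0}.

Define $m_*$ by $q(m_*)=\frac53$. Then $m_*<\frac1{10}$, the function $d-q$ is positive on $[0,m_*)$, and it vanishes at $m_*$. Fix $m\in[0,m_*)$. Near the point $(X,D,Y)=(m,0,Y_0(m))$ we have $D'<0$, so we may use $D$ as the independent variable. For $z=(X,Y)$, system \eqref{XDY} takes the form $D\,dz/dD=\Phi(D,z)$. At this point $\Phi=0$, and $\p_z\Phi$ has eigenvalues $0$ and $q/d\in[\frac12,1)$.

We apply the Briot--Bouquet theorem: if $\Phi$ is analytic, $\Phi(0,z_0)=0$, and no eigenvalue of $\p_z\Phi(0,z_0)$ is a positive integer, then there is a unique analytic solution with $z(0)=z_0$, and it depends analytically on parameters. This gives a trajectory $\mathcal T_m$, with $\xi=0$ at the sonic point. It has $D>0$ for small $\xi<0$ and $D<0$ for small $\xi>0$. For $m$ in a compact subset of $(0,m_*)$, the same construction defines $\mathcal T_m$ for $\gamma$ near $1$, continuously in $(m,\gamma)$. Since $G(0)=\frac{1-m}2$ and $H(0)=\frac{1+m}2$, the functions $X,G,H$ are positive along $\mathcal T_m$ when $m>0$.

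The slope $\Lambda=-Z/D$ is analytic at $\xi=0$ and satisfies
\begin{equation}\label{Lam}
D\Lambda'=\Lambda(d-q)-f+D\Lambda(K-2\omega\Lambda).
\end{equation}
In particular, for $0<m<m_*$,
\begin{equation}\label{Lam0}
\Lambda(0)=\frac{f_0(m)}{(d-q)(m)}>0,\qquad \Lambda(0)\to\infty\quad\text{as }m\uparrow m_* .
\end{equation}

\medskip
\noindent{\it Step 3. The supersonic part.}
We show that for $0<m<m_*$ the trajectory exists for all $\xi>0$, has $D<0$ there, and satisfies $(X,G,H)\to(3,0,0)$.

Follow it while $D<0$ and $X\le1$. By \eqref{Lam0}, $Z>0$ for small $\xi>0$. This persists, because $Z'=f_0>0$ at any zero of $Z$. Hence $X'\ge XY_0(X)$, and $X'$ has a positive lower bound.

Next, $L$ stays positive. At a first zero of $L$ we would have $d=-\omega Z<0$. Then $q>5$, so $X>\frac34$. Also $Q=-Z(d+q)<0$, so $Y'>g(Y)$. Further, $Y=\frac{8X-4}{5+X}\in[\frac13,\frac23]$, where $g\ge1$, and
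\[
X'\le \frac{X(30-14X)}{23}\le\frac{16}{23}.
\]
Thus $L'=\omega Y'-(4-\frac12Y)X'>\frac{23}8-\frac{64}{23}>0$, a contradiction.

If $Y\le1$, then $|D|'=L-K|D|\ge-5|D|$. If $Y\ge1$, then
\[
|D|'=G(4-2X+2Y)+H(3Y-2X)>0 .
\]
So $D$ cannot return to zero, and the trajectory reaches $X=1$.

Whenever $X\ge1$ and $D<0$,
\[
Y=\frac{1+X-2H}{1-G-H}\ge1+X .
\]
It follows that $X\ge1$ from then on, $G'\le-6G$ and $H'\le-4H$. Also $X^2G$ and $X^2H$ are nonincreasing, so $G+H<X^{-2}$. This gives $X'<0$ at $X=4$. The trajectory is therefore global and bounded, and $G,H\to0$. Since $X'=X(3-X+o(1))$, we get $X\to3$.

\medskip
\noindent{\it Step 4. The subsonic part.}
For $0<m<m_*$, let $I_m=(\xi_-,0)$ be the maximal interval on which $\mathcal T_m$ exists with $D>0$. The following three facts hold on every interval $[\xi_1,0)\subset I_m$ on which $X\le1$.

(a) \emph{We have $Z<0$, $H'>0$ and $H<1$.} Indeed, $Z<0$ near $\xi=0$ by \eqref{Lam0}, and $Z'>0$ at any zero of $Z$. Then $2X-3Y>0$ by \eqref{f0}, so $H<H(0)<1$.

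(b) \emph{If $Y\ge0$ at a point, then $X<\frac1{10}$ there.} Indeed, $Y'=4X^2/D>0$ at any zero of $Y$. So $\{Y\ge0\}$ is an interval ending at $0$, and $X'\ge0$ on it.

(c) \emph{If $X=1$, then $X'<0$. If $D'=0$, then $D''<0$.}

The first assertion of (c) follows from (b). Suppose $D'=0$. Then $L<0$, so $P:=-Y>0$ by (b). Differentiating $D'=-L-DK$ and $DY=N$ gives
\begin{equation}\label{D2}
D''=\big(4+\tfrac12P+2D\big)X'-(\omega-PD)Y',\qquad DY'=2H'-X' .
\end{equation}
Here $H'>0$ and $\omega-PD=2H+\frac{3-X}2>0$. If $X'\le0$, then $Y'>0$ and $D''<0$.

Assume now that $X'>0$, that is, $P<2-2X$. Since $H'=-G'=2G(2-X-P)>2GX'/X$, we have
\begin{equation}\label{D3}
DY'>\frac{4G-X}X\,X',\qquad 4G-X=2-3X+D(4+2P).
\end{equation}
The equation $D'=0$ reads $D(4-2X+\frac12P^2)=\omega P+4X-2$. Therefore
\[
D<\frac{3-X^2}{4-2X}\le1,\qquad \omega-PD>\frac{1+5X}2\ge3X .
\]
The same equation gives $D(4-2X)\ge4X-2$. Hence $2D\ge\frac{4X-2}{2-X}\ge3X-2$, and so $4G-X\ge D(2+2P)$. By \eqref{D3},
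\[
(\omega-PD)Y'>(6+6P)X',
\]
and \eqref{D2} gives $D''<0$. This proves (c).

Let $\mathcal B$ be the set of $m\in(0,m_*)$ for which $D'>0$ or $X>1$ somewhere on $I_m$. This set is open. If $m\notin\mathcal B$, then (c) shows that $D'<0$ and $X<1$ on all of $I_m$. In that case $|Y|\le2/D$ by (a), so $I_m=(-\infty,0)$. Moreover $D\to\infty$ as $\xi\to-\infty$. Otherwise $G$ would be bounded. The identity $(X^2G)'=-2X\cdot X^2G$ would then bound $X$ from below and force $X^2G\to\infty$, which is absurd.

Let $\mathcal A$ be the set of $m\notin\mathcal B$ for which $\mathcal T_m$ enters the region $\{D>20,\ X<\frac34\}$. In this region $|Y|\le\frac1{10}$, so $X'>0$ and $D'<0$. A trajectory that enters it stays there as $\xi$ decreases. Hence $\mathcal A$ is open.

\emph{Small $m$ belong to $\mathcal A$.} This follows by continuity from $m=0$, where $X=Y=0$ and $D'=-2-4D$.

\emph{All $m$ close to $m_*$ belong to $\mathcal B$.} Below, $C$ denotes absolute constants. Fix a large number $\Lambda_0$, and take $m$ so close to $m_*$ that $\Lambda(0)>\Lambda_0$. Suppose $m\notin\mathcal B$. Follow $\mathcal T_m$ backward while $\Lambda\ge\Lambda_0$ and $Y\ge-1$. On this interval $|X'|\le C$, and
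\[
Z'=\Lambda(q-\omega Z)+f\ge\Lambda_0/2,\qquad\text{so}\qquad|\xi|\le2|Z|/\Lambda_0\le4/\Lambda_0 .
\]
At a point where $\Lambda=\Lambda_0$ we have $|Z|=\Lambda_0D$ and $|X-m|\le C|\xi|\le CD$. Also $\Lambda_0(d-q)(m)\le f_0(m)$ by \eqref{Lam0}. So \eqref{Lam} gives
\[
D\Lambda'\le D\Lambda_0(C-5\Lambda_0)<0 .
\]
Thus $\Lambda$ cannot fall to $\Lambda_0$ as $\xi$ decreases. The interval therefore ends at a point where $Y=-1$ and $D\le2/\Lambda_0$. There $L\le-\frac12$, so $D'\ge\frac12-C/\Lambda_0>0$. This contradicts $m\notin\mathcal B$.

\medskip
\noindent{\it Step 5. Shooting, for $\gamma$ equal or close to $1$.}
Let
\[
\cU=\big\{D>20,\ 0<H<1,\ \tfrac34<X<\tfrac54\big\}.
\]
For $\gamma$ near $1$, system \eqref{ode} gives $|Y|\le3/D$, $H'>0$, $G'\le-G$ and $D'<0$ in $\cU$. It also gives $X'>0$ on the face $X=\frac34$ and $X'<0$ on the face $X=\frac54$. So a backward trajectory either stays in $\cU$ forever or leaves it transversally through one of these two faces.

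First let $\gamma=1$. If $m\notin\mathcal A\cup\mathcal B$, then $\mathcal T_m$ lies in $\cU$ for all sufficiently negative $\xi$. Choose $m'\in\mathcal A$ and $m''\in\mathcal B$ with $m'<m''$, and put
\[
m_-=\sup(\mathcal A\cap[m',m'']),\qquad m_+=\inf(\mathcal B\cap[m_-,m'']).
\]
The interval $[m_-,m_+]$ meets neither $\mathcal A$ nor $\mathcal B$. By compactness there are $\xi_1<0$, $m_1\in\mathcal A$ and $m_2\in\mathcal B$, with $m_1<m_-\le m_+<m_2$, such that for all $m\in[m_1,m_2]$
\begin{equation}\label{open}
D'<0\ \text{ and }\ X<1\ \text{ on }[\xi_1,0],\qquad \mathcal T_m(\xi_1)\in\cU .
\end{equation}
The trajectory $\mathcal T_{m_1}$ leaves $\cU$ through $X=\frac34$. Since $m_2\in\mathcal B$, the trajectory $\mathcal T_{m_2}$ must reach $X>1$ while in $\cU$. There $Y<0$ and $X'\le-2X(X-1)$, so it leaves through $X=\frac54$.

Property \eqref{open} and these two transversal exits persist for $\gamma$ near $1$. The values of $m\in[m_1,m_2]$ that exit through the two faces form disjoint, nonempty, relatively open sets. Hence, for each such $\gamma$, some $m\in[m_1,m_2]$ gives a trajectory that stays in $\cU$ for all $\xi\le\xi_1$. Along it, $D'<0$ on $(-\infty,0]$.

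On the other side, $(X,G,H)=(3\alpha,0,0)$ is an equilibrium of \eqref{ode}, with $Y=3\sigma$ and eigenvalues $-3,-6,-6$. By Step 3 and compactness, for $\gamma$ near $1$ all $\mathcal T_m$ with $m\in[m_1,m_2]$ converge to it and have $D<0$ for $\xi>0$. This fixes $\gamma_*$.

\medskip
\noindent{\it Step 6. The center and the far field.}
Along the chosen trajectory $X$ is bounded above and below, so $r$ ranges over $(0,\infty)$. As $\xi\to\infty$, we have $X-3\alpha=O(e^{-3\xi})$, $r\asymp e^{3\alpha\xi}$, and $G,H\asymp e^{-6\xi}$. Property (3) follows from this and \eqref{ode}.

As $\xi\to-\infty$, $G$ grows exponentially and $Y=O(1/G)$. Hence $\bar\rho$ has a positive limit, $G\asymp r^{-2}$, and $Y=O(r^2)$. Since $X$ is bounded and $r\p_rX=Y-2X+3\eta$,
\[
X-\tfrac32\eta=r^{-2}\int_0^rY(r_1)\,r_1\,dr_1=O(r^2).
\]
It follows that $\beta=\bar b/r^2$ also has a positive limit. Put $z=r^2$. By \eqref{GH} and $DY=N$, we have $Y=z\Upsilon$, where $\Upsilon$ is a smooth function of $(X,\bar\rho,\beta,z)$ near the limit point. Regard $\Upsilon$ as a function of $z$ and let $\widetilde\Upsilon(z)=\int_0^1t\,\Upsilon(tz)\,dt$. Then
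\[
\p_zX=\frac{\Upsilon-\widetilde\Upsilon}2,\qquad \p_z\log\bar\rho=-\frac\Upsilon{2X},\qquad\p_z\log\beta=-\frac{\widetilde\Upsilon}{2X}.
\]
By induction, $X,\bar\rho,\beta$ are $C^\infty$ in $z$ up to $z=0$. So the profile is smooth on $\R^2$, and (1) holds. Property (2) follows from the signs of $D$ and $D'$, and from $\p_rM(0)=\eta/(2\bar c(0))$.
\end{proof}

\begin{remark}\label{nofield}
The magnetic field is essential. For $\bar b=0$ and general exponents with $\eta=2\alpha-\sigma$, the last equation of \eqref{ode} becomes
\[
DY=3(\eta+1-2\alpha)-X-9\alpha(1-\alpha)/X .
\]
If $\frac12\le\alpha\le1$ and $X>0$, the right side is at most $3(\eta-1)$. So no such smooth profile with $\eta<1$ can cross the sonic circle.
\end{remark}

\section{Linearized problem}

Fix $\gamma\in[1,\gamma_*)$ and the profile. Note that $\frac13\le\delta\le\alpha\le1$, $\alpha>\frac12$ and $\sigma/\alpha<2$. We use the unknowns $\Pi=p+\frac12B^2$, $u$ and $b=B/\rho$. The values of $\Pi>0$ and $b$ determine $\rho$. Put $\Gamma=\gamma p+B^2=\rho c^2$.

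Let $s=-\log\tau$, $s_0=-\log T\ge1$ and $y=x/\tau^\alpha$. Rescale the unknowns as in \eqref{ss}. We write $U$ for the rescaled velocity and keep the other letters. With $V=\alpha y+U$, radial solutions of \eqref{mhd} satisfy
\begin{equation}\label{resc}
\left\{\begin{aligned}
&\p_sb-\eta b+V\cdot\nabla b=0,\\
&\p_s\Pi+\gamma\sigma\Pi+V\cdot\nabla\Pi+\Gamma\dv U=0,\\
&\p_sU+(1-\alpha)U+V\cdot\nabla U+\rho^{-1}\nabla\Pi=\nu e^{-\delta s}\rho^{-1}\Delta U .
\end{aligned}\right.
\end{equation}

Choose a smooth radial cutoff $0\le\chi(x)\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. In physical variables, let the \emph{background} $(b_*,\Pi_*,u_*)$ be $\chi$ times the solution \eqref{ss} plus $1-\chi$ times the far field state. A star marks quantities computed from it. Let $\theta=b_*\rho_*^{1/2}/c_*\in[-1,1]$.

Write $\jy=(1+|y|^2)^{1/2}$. We say $f\in S^l$ if $|\nabla^jf|\le C_j\jy^{l-j}$ for all $j$, uniformly in $s\ge1$. In rescaled variables,
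\begin{equation}\label{symb}
\begin{gathered}
c_*,\ U_*/c_*,\ \theta\in S^0,\qquad \rho_*^{-1}\in S^{\sigma/\alpha},\\
\nabla(\log\rho_*,\log c_*)\in S^{-1},\qquad \tau\p_t(\log\rho_*,\log c_*,\theta)\in S^{-1}.
\end{gathered}
\end{equation}
Here $\p_t$ acts on the physical quantities at fixed $x$. For $|x|\le1$, \eqref{symb} follows from Theorem \ref{profile}(3). For $1\le|x|\le2$, the physical background and its time derivative have bounded $x$ derivatives, $\Pi_*$ is bounded below, and $\jy\asymp\tau^{-\alpha}$. For $|x|\ge2$ the background is constant.

Define the perturbation $W=(w_0,w_1,w)\in\R\times\R\times\R^2$ by
\[
b=b_*+c_*\rho_*^{-1/2}w_0,\qquad\Pi=\Pi_*+\Gamma_*w_1,\qquad U=U_*+c_*w .
\]
Let $J_1=\Gamma/\Gamma_*$ and $J_2=\rho_*/\rho$. The ratio $R=\rho/\rho_*$ solves
\[
\frac{1-\theta^2}\gamma(R^\gamma-1)+\frac{(\theta+w_0)^2R^2-\theta^2}2=w_1 .
\]
So for small $W$, $J_1$ and $J_2$ are smooth functions of $(\theta,w_0,w_1)$, equal to $1$ at $W=0$. Set $J=\operatorname{diag}(1,J_1,J_2,J_2)$. Define constant symmetric matrices $E^i$ by $E^i\p_iW=(0,\dv w,\nabla w_1)$. Then \eqref{resc} becomes
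\begin{equation}\label{W}
\p_sW+V\cdot\nabla W+c_*JE^i\p_iW=\mathcal G+\big(0,0,\hat\nu J_2\Delta w+h\big)+F .
\end{equation}
The terms on the right are as follows. We have $\hat\nu=\nu e^{-\delta s}/\rho_*$ and
\[
h=\hat\nu J_2\Big(2\nabla\log c_*\cdot\nabla w+\frac{\Delta c_*}{c_*}w\Big)+\hat\nu(J_2-1)\frac{\Delta U_*}{c_*}.
\]
With $\mathcal Df=\tau(\p_t+u\cdot\nabla_x)\log f$, computed in physical variables, the components of $\mathcal G$ are
\begin{align*}
&-w_0\mathcal D(c_*\rho_*^{-1/2})-\rho_*^{1/2}w\cdot\nabla b_*,\\
&-w_1\mathcal D\Gamma_*-c_*\Gamma_*^{-1}w\cdot\nabla\Pi_*-(J_1-1)\dv U_*-J_1w\cdot\nabla c_*,\\
&-w\,\mathcal Dc_*-w\cdot\nabla U_*-(J_2-1)c_*\Gamma_*^{-1}\nabla\Pi_*-J_2c_*w_1\nabla\log\Gamma_* .
\end{align*}
By \eqref{symb}, $\mathcal G(y,s,W)$ vanishes at $W=0$, and it belongs to $S^{-1}$ together with its $W$ derivatives. Finally, $F$ is the residual of the background. It is the sum of $(0,0,\hat\nu\Delta U_*/c_*)\in e^{-\delta s}S^{\sigma/\alpha-2}$ and a term in $e^{-s}S^0$ supported in $1\le|x|\le2$.

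We use the norms
\[
\|W\|_{n,a}^2=\sum_{j=0}^n\int_{\R^2}\jy^{2j-2a-2}|\nabla^jW|^2\,dy .
\]
Up to constants, these are weighted $\ell^2$ sums of $H^n$ norms over dyadic annuli rescaled to unit size. The Sobolev, interpolation and Moser inequalities therefore apply annulus by annulus. In particular,
\begin{equation}\label{sob}
\jy^j|\nabla^jW|\le C\jy^a\|W\|_{n,a}\quad(j\le n-2),\qquad \|F\|_{n,0}\le C_ne^{-\delta s}.
\end{equation}

Linearizing \eqref{W} without cutoff and viscosity gives the operator
\[
\cL W=-\mathbf A^i\p_iW+\bar{\mathcal G}(y)W,\qquad \mathbf A^i=v^iI+\bar cE^i,\qquad \bar{\mathcal G}\in S^{-1}.
\]
We first construct a weight that detects damping at high frequency.

\begin{lemma}\label{weight}
There is a smooth radial function $\varphi\asymp\jy$ such that $\ell=\p_r\log\varphi$ satisfies $\ell=r^{-1}-C_1r^{-2}$ for large $r$, and
\[
\Theta:=\p_r|v|-\ell|v|-|\p_r\bar c-\ell\bar c|\ge\kappa\jy^{-1}\qquad\text{for some }\kappa>0 .
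\]
\end{lemma}

\begin{proof}
The choice $\varphi=\bar c$ gives $\Theta=\bar c\,\p_rM$, which is positive on a neighborhood of $[0,r_s]$. Since $\bar U,\bar c\in S^0$, the choice $\ell=r^{-1}-C_1r^{-2}$ with $C_1$ large gives $\Theta\ge r^{-1}$ for large $r$. On any compact subset of $(r_s,\infty)$ we have $|v|>\bar c$, so a sufficiently negative constant $\ell$ gives $\Theta>0$. As $\Theta$ is concave in $\ell$, a partition of unity joins the three choices.
\end{proof}

Let $\Psi=\varphi^{2n}\jy^{-2a-2}$ and
\[
\cE^{\rm lin}_{n,a}=\int\Psi|\nabla^nW|^2+\jy^{-2a-2}|W|^2\,dy\asymp\|W\|_{n,a}^2 .
\]

\begin{lemma}\label{lin}
There is $k\ge4$ such that for $n\ge k$ and $a\in\{0,\frac12\}$, radial solutions of $\p_sW=\cL W$ satisfy, for some $\kappa_n>0$,
\begin{equation}\label{linE}
\frac d{ds}\cE^{\rm lin}_{n,a}+2a\alpha\,\cE^{\rm lin}_{n,a}+\kappa_n\|W\|_{n,a+1/2}^2\le C_n\|W\|_{0,a+1/2}^2 .
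\end{equation}
\end{lemma}

\begin{proof}
We have $\mathbf A^i-\alpha y^iI\in S^0$. Hence
\[
\p_i(\jy^{-2a-2}\mathbf A^i)=\jy^{-2a-2}\big(-2a\alpha I+O(\jy^{-1})\big),
\]
and for every $a\ge0$
\begin{equation}\label{zero}
\frac d{ds}\|W\|_{0,a}^2+2a\alpha\|W\|_{0,a}^2\le C\|W\|_{0,a+1/2}^2 .
\end{equation}
Write $W_j=\nabla^jW$, $\mathbf A^r=y_i\mathbf A^i/r$ and $E^r=y_iE^i/r$. Differentiating the equation $n$ times and integrating by parts gives
\begin{align*}
\frac12\frac d{ds}\int\Psi|W_n|^2\le{}&\int\Psi\big(-a\alpha+C_0\jy^{-1}\big)|W_n|^2+n\int\Psi\,\mathcal Q\\
&+C_n\|W\|_{n,a+1/2}\|W\|_{n-1,a+1/2},
\end{align*}
where $C_0$ does not depend on $n$ and
\[
\mathcal Q=\ell\,\mathbf A^rW_n\cdot W_n-(\p_j\mathbf A^i)\p_iW_{n-1}\cdot\p_jW_{n-1}.
\]

Near the origin, $\ell=O(r)$ and $\p_j\mathbf A^i=\frac\eta2\delta_{ij}I+O(r)$. So $\mathcal Q\le-\frac\eta4|W_n|^2$ on a small disc that does not depend on $n$.

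Outside this disc, split the gradient of $W_{n-1}$ into radial and tangential parts. Since $W$ is radial, the tangential part is bounded by $C_n|W_{n-1}|/r$. All coefficients of $\mathcal Q$ are $O(\jy^{-1})$, because $r\ell-1=O(r^{-1})$. The purely radial part of $\mathcal Q$ is the quadratic form of the matrix
\[
-(\p_r|v|-\ell|v|)I-(\p_r\bar c-\ell\bar c)E^r\le-\Theta I ,
\]
evaluated at $\p_rW_{n-1}$. Thus, after decreasing $\kappa$, we have everywhere
\[
\mathcal Q\le-\kappa\jy^{-1}|W_n|^2+C_n\jy^{-2}|W_n||W_{n-1}| .
\]
Choose $k\ge4$ with $k\kappa\ge C_0+1$. Interpolate the intermediate derivatives and add \eqref{zero} to obtain \eqref{linE}.
\end{proof}

Let $\mathcal X$ be the completion of the radial $C_c^\infty$ fields in the norm $\|\cdot\|_{k,1/2}$. The system $\p_sW=\cL W$ is symmetric hyperbolic with coefficients of at most linear growth. So it preserves $C_c^\infty$, and by \eqref{linE} it defines a strongly continuous semigroup $e^{s\cL}$ on $\mathcal X$.

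\begin{lemma}\label{split}
There are $\vartheta\in(\frac15,\frac14)$, $\kappa'>0$, and a finite rank projection $\mathcal P$ on $\mathcal X$ commuting with $e^{s\cL}$, such that
\[
\|e^{s\cL}(I-\mathcal P)\|\le Ce^{-(\vartheta+\kappa')s}.
\]
The space $\mathcal X_u=\mathcal P\mathcal X$ has an inner product for which $(\cL z,z)\ge(\kappa'-\vartheta)|z|^2$. There is a linear map $\iota$ from $\mathcal X_u$ to the radial $C_c^\infty$ fields with $\mathcal P\iota=I$.
\end{lemma}

\begin{proof}
By \eqref{zero} with $a=1$ and \eqref{linE} with $a=\frac12$,
\[
\|e^{j\cL}W\|_{k,1/2}\le Ce^{-\alpha j/2}\|W\|_{k,1/2}+C_j\|W\|_{0,1},\qquad j=1,2,\dots
\]
The unit ball of $\mathcal X$ is precompact in $\|\cdot\|_{0,1}$. Hennion's theorem \cite{He} states that, under such an inequality and such compactness, the essential spectral radius is at most the exponential rate in the first term. Thus the essential spectral radius of $e^\cL$ is at most $e^{-\alpha/2}<e^{-1/4}$.

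Choose $\vartheta\in(\frac15,\frac14)$ so that the spectrum of $e^\cL$ misses the circle of radius $e^{-\vartheta}$. Let $\mathcal P$ be the Riesz projection for the part outside this circle. It has finite rank and preserves real fields. The spectral radius formula gives the decay estimate. On $\mathcal X_u$ the operator $\cL$ is a matrix whose eigenvalues have real part greater than $-\vartheta$, which gives the inner product. Finally, $\mathcal P$ maps the dense subspace of $C_c^\infty$ fields onto $\mathcal X_u$, which gives $\iota$.
\end{proof}

\section{Nonlinear problem}

Fix $n=k+2$. For small $W$ define
\[
\cE_a=\int\Psi\,J^{-1}\nabla^nW\cdot\nabla^nW+\jy^{-2a-2}J^{-1}W\cdot W\,dy\asymp\|W\|_{n,a}^2 .
\]
The solutions of Theorem \ref{local} have $W(s)\in\mathcal S$, which justifies the computations below.

\begin{lemma}\label{non}
There is $\varepsilon_0>0$ such that, while $\|W\|_{n,0}\le\varepsilon_0$, a radial solution of \eqref{W} satisfies, for $a\in\{0,\frac12\}$,
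\begin{equation}\label{nonE}
\frac d{ds}\cE_a+2a\alpha\,\cE_a\le C\|W\|_{0,a+1/2}^2+Ce^{-\delta s}\big(\cE_a+\cE_a^{1/2}\big).
\end{equation}
Moreover, $\mathcal R=\p_sW-\cL W$ satisfies
\begin{equation}\label{rem}
\|\mathcal R\|_{k,1/2}\le C\big(\|W\|_{n,0}+e^{-\delta s}\big)\|W\|_{n,1/2}+Ce^{-\delta s}.
\end{equation}
The constants do not depend on $s_0$.
\end{lemma}

\begin{proof}
The matrices $J^{-1}(V^iI+c_*JE^i)$ are symmetric. So we can repeat the proof of Lemma \ref{lin} with the symmetrizer $J^{-1}$. The term $-2a\alpha\cE_a$ comes from $\alpha y\cdot\nabla$, as before. There are four kinds of new terms.

\emph{Nonlinear inviscid terms.} Apart from $\alpha y\cdot\nabla$, the first order coefficients lie in $S^0$, and the zero order ones lie in $S^{-1}$. Also, by \eqref{W}, \eqref{symb} and \eqref{sob},
\[
|(\p_s+\alpha y\cdot\nabla)J^{-1}|\le C\big(\varepsilon_0\jy^{-1}+e^{-\delta s}\big).
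\]
By the Moser inequalities, these terms contribute at most $C\varepsilon_0\|W\|_{n,a+1/2}^2+Ce^{-\delta s}\cE_a$. For small $\varepsilon_0$, the first part is absorbed by the term with $\kappa_n$ in \eqref{linE}.

\emph{Cutoff terms.} The linearized inviscid coefficients of \eqref{W} differ from those of $\cL$ only where $|y|\ge e^{\alpha s}$. The differences lie in $S^0$ at first order and in $S^{-1}$ at order zero. Since $\jy^{-1}\le e^{-\delta s}$ there, they contribute at most $Ce^{-\delta s}\cE_a$.

\emph{Viscous terms.} By \eqref{symb},
\[
0<\hat\nu\le Ce^{-\delta s}\jy^2,\qquad|\nabla^j\hat\nu|\le C_j\hat\nu\jy^{-j}.
\]
Pair $\nabla^n(\hat\nu J_2\Delta w+h)$ with $\Psi J_2^{-1}\nabla^nw$ and integrate the leading term by parts. This gives $-\int\Psi\hat\nu|\nabla^{n+1}w|^2$. Every other term containing $\nabla^{n+1}w$ is bounded by
\[
C\int\Psi\hat\nu\jy^{-1}|\nabla^{n+1}w||\nabla^nw|\le\epsilon\int\Psi\hat\nu|\nabla^{n+1}w|^2+C_\epsilon e^{-\delta s}\cE_a
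\]
for any $\epsilon>0$. The remaining terms have at most $n$ derivatives on each factor of $W$. By \eqref{sob} and the Moser inequalities they are bounded by $Ce^{-\delta s}\cE_a$. The viscous terms in the zero order energy obey the same bound.

\emph{The residual.} By \eqref{sob}, $F$ contributes at most $Ce^{-\delta s}\cE_a^{1/2}$.

This proves \eqref{nonE}. The same four kinds of terms make up $\mathcal R$. They involve at most two derivatives of $W$, so the product estimates give \eqref{rem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
For $\zeta$ in the closed unit ball of $\mathcal X_u$, take
\[
W(s_0)=e^{-\vartheta s_0}\iota\zeta .
\]
For large $s_0$, that is, for small $T$, the corresponding physical data are smooth, radial, of positive density, and constant outside a compact set. Let $W$ be the solution given by Theorem \ref{local}, and put $z=\mathcal PW$. Consider an interval starting at $s_0$ on which
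\begin{gather}
|z(s)|\le e^{-\vartheta s},\label{b1}\\
\|W(s)\|_{n,1/2}\le C_*e^{-\vartheta s},\qquad\|W(s)\|_{n,0}\le C_*e^{-\vartheta s_0}.\label{b2}
\end{gather}
We choose $C_*$ first and then take $s_0$ large. Below, $C$ is independent of both, and $o(1)\to0$ as $s_0\to\infty$ with $C_*$ fixed.

Since $\vartheta<\delta$, estimate \eqref{rem} gives
\begin{equation}\label{small}
\|\mathcal R(s)\|_{k,1/2}\le o(1)\,e^{-\vartheta s}.
\end{equation}
Duhamel's formula and Lemma \ref{split} yield $\|(I-\mathcal P)W\|_{k,1/2}\le Ce^{-\vartheta s}$. Together with \eqref{b1}, this shows
\[
\|W\|_{0,1}\le\|W\|_{0,1/2}\le Ce^{-\vartheta s}.
\]
Now \eqref{nonE} gives
\[
\frac{d\cE_{1/2}}{ds}+\alpha\cE_{1/2}\le Ce^{-2\vartheta s},\qquad
\frac{d\cE_0}{ds}\le Ce^{-2\vartheta s}+o(1)\,e^{-2\vartheta s_0}e^{-\delta(s-s_0)}.
\]
As $\alpha>2\vartheta$, we obtain $\cE_{1/2}\le Ce^{-2\vartheta s}$ and $\cE_0\le Ce^{-2\vartheta s_0}$. For large $C_*$ this improves \eqref{b2} by a factor of two. By \eqref{sob} and Theorem \ref{local}, the solution therefore continues, and satisfies \eqref{b2}, for as long as \eqref{b1} holds.

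We have $\p_sz=\cL z+\mathcal P\mathcal R$. At a time of equality in \eqref{b1}, Lemma \ref{split} and \eqref{small} give
\[
\frac d{ds}\big(e^{\vartheta s}|z|\big)\ge\kappa'-o(1)>0 .
\]
Suppose equality were reached for every $\zeta$, at a first time $s(\zeta)$. By this transversality $s(\zeta)$ would be continuous, and $s(\zeta)=s_0$ when $|\zeta|=1$. Then $\zeta\mapsto e^{\vartheta s(\zeta)}z(s(\zeta))$ would retract the unit ball of $\mathcal X_u$ onto its boundary, contradicting Brouwer's theorem. So for some $\zeta$, \eqref{b1} and \eqref{b2} hold for all $s\ge s_0$. If $\mathcal X_u=\{0\}$, no selection is needed.

This solution is smooth on $[0,T)$. The first bound in \eqref{b2} and \eqref{sob} give \eqref{conv}. The second shows that $W$ is uniformly small. Hence, in physical variables,
\[
\rho\asymp\rho_*,\qquad |u|\le Cc_*,\qquad B^2\le C\rho_*c_*^2 .
\]
By Theorem \ref{profile}(3), this gives \eqref{rhobd}, the boundedness of $u$ and $B$ away from the origin, and the upper bounds for $\|u\|_{L^\infty}$ and $\|B\|_{L^\infty}$. The lower bounds follow from \eqref{conv}, because $\bar b>0$ for $y\neq0$ and $\nabla\bar U(0)=-\frac\sigma2I$. Finally, $\tau^\sigma\rho(0,t)\to\bar\rho(0)>0$, so the life span is exactly $T$.
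\end{proof}

\end{document}
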